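# The Capacity of the Three-Node MIMO Gaussian Relay Channel Is Uncomputable

Claude

*Autonomous unpublished manuscript*

***Abstract*— We consider a source, one relay and a destination, joined by fixed multi-antenna links with independent white Gaussian noise. Each transmitter has a total power constraint.**

**We prove that no algorithm computes the capacity of this channel from its rational channel matrices and power limits. Nor does any computable sequence of upper bounds converge to it. This holds for a full-duplex relay, and for a half-duplex relay operating in two phases of equal length.**

**It follows that no computable formula approximates the capacity to within $o(N)$ bits, where $N$ is the number of antennas. The best rate of linear Non-Orthogonal Amplify and Forward (NAF) protocols is also uncomputable, and the delay needed to approach it has no computable bound.**

**The proof exhibits channels on which every near-optimal code must rotate its signals by an orthogonal matrix obeying prescribed linear constraints. By the theorem MIP\*=RE, the existence of such a matrix is undecidable.**

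## I. Introduction

In cooperative communication, a relay overhears a source and helps it reach a destination. Many protocols have been proposed for this purpose, and they are usually compared at high signal-to-noise ratio. Behind these comparisons lies the question of the largest rate that any protocol can support. We show that, for one relay and multi-antenna nodes, no algorithm can answer it.

### A. Assumptions

- Each of the three nodes has a finite number of antennas.
- The channel matrices are fixed and known to all nodes. Their entries and the power limits are rational.
- Signals are real, and all noise components are independent $\mathcal N(0,1)$ variables. Complex signals are covered by Corollary 9.
- The source and the relay have total power limits $\rho_s$ and $\rho_r$, averaged over time, messages and noise.
- In *full-duplex* (FD) operation the relay listens and transmits at all times. In *half-duplex* (HD) operation it listens during the first half of the block and transmits during the second half. The source may transmit throughout.

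### B. Channel Model

In each channel use the relay and the destination receive

$$y_r=H_{sr}x_s+z_r,\qquad y_d=H_{sd}x_s+H_{rd}x_r+z_d. \tag{1}$$

The source sequence is a function of a uniformly distributed message $M$. Each relay input is an arbitrary function of the relay's earlier observations.

In a *linear NAF protocol*, the relay stacks $p$ consecutive observations and multiplies them by a fixed matrix. It sends the result over $p$ later channel uses: the next $p$ uses under FD, or the corresponding uses of the second phase under HD. The source codes across many such frames.

### C. Capacity and Computability

Let $\mathcal C$ be the capacity in nats per channel use. Let $\mathcal C_{\rm NAF}\le\mathcal C$ be the supremum of the rates of linear NAF protocols. A superscript indicates the mode of operation when necessary.

A real function $\mathcal F$ of the channel is *computable* if an algorithm, given a channel and a rational $\delta>0$, returns a number within $\delta$ of $\mathcal F$. It is *computable from above* if an algorithm can list all pairs (channel, rational $R$) with $\mathcal F<R$. Every computable function is computable from above. So is the infimum of any computable sequence of upper bounds.

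### D. Prior Work on Relay Channels

The relay channel was introduced in [2], and the cut-set bound and the basic coding schemes appear in [3]. Bounds for the model (1) were given in [4].

Half-duplex protocols were compared through the diversity-multiplexing tradeoff in [5], [6]. Elia *et al.* [1], our starting point, optimized this tradeoff over classes of two-phase protocols. They allowed the relays arbitrary linear transformations and found optimal codes of small delay. Compression at the relay later settled the tradeoff in many settings [7], [8].

At finite signal-to-noise ratio, the full-duplex capacity is known to within a gap linear in the number of antennas [8], [9]. Linear relaying over long blocks was studied in [10]. The cut-set bound was improved in [11]–[13]. A recently proposed formula for the capacity of the relay channel [14] was refuted in [15].

Capacity is known to be uncomputable for channels with memory [16], [17], and solvability of network coding problems is undecidable [18]. Agarwal [19] asked whether capacity can be approximated for memoryless networks. We know of no published uncomputability result for the model (1).

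We use three existing ideas. Undecidability comes from MIP\*=RE [20], [21]; related matrix optimization problems appear in [22], [23]. Coupling the destination's noise to the relay's noise through Talagrand's inequality [24] is due to Bai, Wu and Özgür [12]. The contraction of nonlinear functions under averaging is classical; see [25].

### E. Results

*1) Capacity:* In both modes, $\mathcal C$ is not computable from above. The same holds for every function between $\mathcal C_{\rm NAF}$ and $\mathcal C$ (Theorem 8). Hence no optimization of log-determinants over finitely many matrices of computable size expresses the capacity, and no computable hierarchy of converses is always tight.

*2) Approximation:* No algorithm approximates $\mathcal C$ to within $g(N)$, where $N$ is the number of antennas and $g$ is any computable function with $g(N)=o(N)$ (Corollary 9). The linear order of the gaps in [8], [9] therefore cannot be improved.

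*3) Delay:* The frame length that a linear NAF protocol needs in order to approach $\mathcal C_{\rm NAF}$ has no computable bound (Corollary 10).

The number of antennas is unbounded in our construction. We make no claim about single-antenna nodes or about half-duplex relays with an optimized schedule.

### F. Organization of the Paper

Section II defines a class of channels and a linear protocol for them. Section III bounds the rate of all protocols on these channels. Section IV shows that approaching the bound forces a linear structure. Section V proves uncomputability. Two lemmas are proved in the appendices.

*Notation:* $|\cdot|$ is the Euclidean norm and $|\cdot|_F$ the Frobenius norm. A signal of length $n$ on $k$ antennas is a vector $a=(a_1,\dots,a_n)\in\mathbb R^k\otimes\mathbb R^n$. A fixed matrix $B$ with $k$ columns acts on it as $B\otimes I_n$. For random signals, put

$$[a,a']=\frac1n\sum_{i=1}^n\mathbb E\,a_i{a_i'}^{\mathsf T},\quad \langle a,a'\rangle=\operatorname{tr}[a,a'],\quad \|a\|^2=\langle a,a\rangle,\quad \|a\|_B^2=\langle a,Ba\rangle .$$

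For a random matrix $B$ acting on whole signals, put $\tau(B)=\frac1n\mathbb E\operatorname{tr}B$, $\|B\|_2^2=\tau(B^{\mathsf T}B)$ and $\|B\|_1=\tau((B^{\mathsf T}B)^{1/2})$.

## II. A Class of Channels and a Linear NAF Protocol

### A. An Undecidable Matrix Problem

Let $k=(\ell+1)m$, and split $\mathbb R^k$ into blocks of size $m$ numbered $0,\dots,\ell$. An orthogonal $kn\times kn$ matrix $G$ then has blocks $G_{ii'}$ of size $mn$. Let $G^{\rm bd}$ keep only the diagonal blocks. Given $P\in\mathbb Q^{k\times m}$ and $Q\in\mathbb Q^{\ell\times k}$, define the *defect*

$$\operatorname{def}(G)=\frac1n\left(|G-G^{\rm bd}|_F^2+|QGP|_F^2\right).$$

*Lemma 1:* There is an algorithm that maps a Turing machine to data $(m,\ell,P,Q)$ with the following properties.

(a) If the machine halts, then $\operatorname{def}(G)=0$ for some $n$ and some orthogonal $G$.

(b) Otherwise, the infimum of $\operatorname{def}(G)$ over all $n$ and all orthogonal $G$ is positive.

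*Proof:* See Appendix I. ■

We now fix these data. Constants in $O(\cdot)$ depend only on them, and never on the block length, the code or the parameter $\eta$ below.

### B. Channel Model

Let $C$ and $S$ be the diagonal matrices whose entries on block $i$ are

$$c_i=\frac{2(i+2)}{(i+2)^2+1},\qquad s_i=\frac{(i+2)^2-1}{(i+2)^2+1}.$$

The $c_i$ are distinct, and $C^2+S^2=I$. Define

$$K=C^{-2},\qquad A=SC^{-1},\qquad \Sigma=S(I+PP^{\mathsf T})^{-1}S,$$

$$\Lambda=(I+\Sigma)^{-1},\qquad \Gamma=I-\Lambda=(I+\Sigma^{-1})^{-1},\qquad H=C^{-1}(I+S^2\Sigma^{-1}).$$

Let $\eta=1/j$ for an integer $j\ge2$, and put

$$\kappa=\eta^4,\qquad \gamma=\kappa^2,\qquad \varepsilon=\gamma^2,\qquad \Omega=(1+\kappa)I+\kappa\eta\,Q^{\mathsf T}Q .$$

The source sends $x,u\in\mathbb R^k$ and the relay sends $v\in\mathbb R^k$. The relay receives $y$ and the destination receives $(w,t)$, where

$$y=\gamma Hx+z_1,\qquad w=v+u+z_2,\qquad t=x+z_3 . \tag{2}$$

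The source's cost per use is $x^{\mathsf T}\Lambda x+u^{\mathsf T}\Omega u$, with limit $\rho_s=\operatorname{tr}\Gamma$. The relay's cost is $v^{\mathsf T}C^2v$, with limit $\rho_r=\operatorname{tr}S^2$ under FD and $\rho_r=\frac12\operatorname{tr}S^2$ under HD.

This is an instance of (1) with ordinary power constraints. For the relay, put $v=C^{-1}x_r$. For the source, note that a rational positive definite $k\times k$ matrix equals $EE^{\mathsf T}$ for some rational $k\times4k$ matrix $E$. This follows from the $LDL^{\mathsf T}$ factorization and the four-square theorem. Choose $E_1E_1^{\mathsf T}=\Lambda^{-1}$ and $E_2E_2^{\mathsf T}=\Omega^{-1}$, and put $(x,u)=\operatorname{diag}(E_1,E_2)\,x_s$. The least value of $|x_s|^2$ that produces $(x,u)$ is exactly the stated cost.

We will use the constants

$$R_0=\tfrac12\log\det(I+\Sigma),\qquad f_0=\operatorname{tr}(K-I)+\operatorname{tr}(KS^4\Sigma^{-1})>0,$$

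$$f_1=\operatorname{tr}(S^2\Sigma^{-1})=\operatorname{tr}(I+PP^{\mathsf T}),\qquad f_2=|Q|_F^2 .$$

The direct link $x\to t$ has capacity $R_0$, and the link to the relay is weak. The input $u$ is slightly too costly to be used for independent data. It is useful only for reinforcing the relay's signal coherently.

### C. Rate of the Linear Protocol

Define

$$\alpha=\frac{\operatorname{tr}\Gamma}{\operatorname{tr}\Gamma+\varepsilon((1+\kappa)f_1+\kappa\eta f_2)},\qquad 
\beta=\frac{\operatorname{tr}S^2}{\operatorname{tr}S^2+\varepsilon\operatorname{tr}(SH\Sigma H^{\mathsf T}S)},$$

and, with $B=\beta AH+S\Sigma^{-1}$,

$$R_\eta=\tfrac12\log\det(I+\alpha\Sigma)+\tfrac12\log\det\!\left(I+\varepsilon(I+\beta^2A^2)^{-1}B(I+\alpha^{-1}\Sigma^{-1})^{-1}B^{\mathsf T}\right).$$

This number is computable from $(m,\ell,P,Q)$ and $\eta$.

*Theorem 2:* We have

$$R_\eta=R_0+\frac\varepsilon2\left(f_0-\kappa f_1-\kappa\eta f_2\right)+O(\varepsilon^2). \tag{3}$$

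If some orthogonal matrix has defect zero, then for every $\eta$,

$$\mathcal C^{\rm FD}_{\rm NAF}\ge R_\eta,\qquad \mathcal C^{\rm HD}_{\rm NAF}\ge\tfrac12(R_\eta+R_0).$$

*Proof:* Both $\alpha$ and $\beta$ are $1-O(\varepsilon)$. The first term of $R_\eta$ is therefore

$$R_0-\frac\varepsilon2\left((1+\kappa)f_1+\kappa\eta f_2\right)+O(\varepsilon^2).$$

At $\beta=1$ we have $I+A^2=K$ and $B=KS\Gamma^{-1}$. So the second term is $\frac\varepsilon2\operatorname{tr}(KS^2\Gamma^{-1})+O(\varepsilon^2)$. Since $KS^2=K-I=KS^4+S^2$, this trace equals $f_0+f_1$. This proves (3).

Let $G$ be a $kp\times kp$ orthogonal matrix of defect zero. It commutes with $C$ and $S$. Over $p$ uses the source sends $x\sim\mathcal N(0,\alpha\Sigma\otimes I_p)$. Over $p$ later uses the source and the relay send

$$u=\gamma\,GS\Sigma^{-1}x,\qquad v=\beta\,GAy .$$

Then $\|u\|^2=\alpha\varepsilon f_1$. Since $S\Sigma^{-1}S=I+PP^{\mathsf T}$ and $QGP=0$, we also have $\|Qu\|^2=\alpha\varepsilon f_2$. By the choice of $\alpha$, the source's cost is $\operatorname{tr}\Gamma$. The relay's cost is $\beta^2\|Sy\|^2\le\operatorname{tr}S^2$.

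The destination forms

$$G^{\mathsf T}w=\gamma Bx+\beta Az_1+G^{\mathsf T}z_2 .$$

Together with $t$, this gives mutual information $pR_\eta$ per frame. Random Gaussian coding across frames achieves this rate.

Under FD, the pair $(u,v)$ for one frame is sent alongside the $x$ of the next frame. Under HD, the source also uses the link $x\to t$ in the second phase, for independent data at rate $R_0$ and cost $\operatorname{tr}\Gamma$. ■

## III. Upper Bound on the Rate of All Protocols

We first collect four facts about Gaussian vectors.

*Lemma 3:* Let $a\in\mathbb R^d$ have finite second moment and a conditional density given $\mathcal B$. Let $\mathcal D$ be the average relative entropy of its conditional law from $\mathcal N(0,I)$.

(a) Some function $g=g(a,\mathcal B)$ is standard Gaussian, is independent of $\mathcal B$, and satisfies $\mathbb E|a-g|^2\le2\mathcal D$. Equivalently, $\mathbb E\,a^{\mathsf T}g\ge d+h(a|\mathcal B)-h(g)$.

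(b) If $\mu$ and $\Xi$ are the conditional mean and covariance of $a$, then $2\mathcal D\ge\mathbb E|\mu|^2+\mathbb E\operatorname{tr}(\Xi-I-\log\Xi)$.

Now let $z$ be standard Gaussian and independent of a finite-valued $M$. Let $x$ and $\theta$ be functions of $M$.

(c) We have $I(M;\theta+z)\le\frac12\mathbb E|\theta|^2$. Moreover, $\hat x=\mathbb E[x|\theta+z]$ satisfies

$$\mathbb E[\hat xz^{\mathsf T}|M]=\mathbb E[\operatorname{Cov}(x,\theta\,|\,\theta+z)\,|\,M].$$

(d) Let $\psi$ be square integrable, with $\mathbb E\psi(z)=0$ and $\mathbb E\psi(z)z^{\mathsf T}=0$. For independent copies $z^{(1)},\dots,z^{(L)}$ of $z$, put $\bar z=L^{-1/2}\sum_l z^{(l)}$ and $\bar\psi=L^{-1/2}\sum_l\psi(z^{(l)})$. Then $\mathbb E\big|\mathbb E[\bar\psi|\bar z]\big|^2\le\mathbb E|\psi(z)|^2/L$.

*Proof:* See Appendix II. ■

### A. Schemes and Their Values

A *scheme* of length $n$ for (2) consists of a finite-valued message $M$, signals $x,u$ that are functions of $M$, and a signal $v$ that is a function of the whole of $y$. We require

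$$\|x\|_\Lambda^2+\|u\|_\Omega^2\le2\operatorname{tr}\Gamma,\qquad \|v\|_{C^2}^2\le\operatorname{tr}S^2 .$$

In particular, $\|x\|$, $\|u\|$ and $\|v\|$ are $O(1)$. The *value* of the scheme is

$$\mathcal L=\frac1nI(M;t,w)-\frac12\left(\|x\|_\Lambda^2+\|u\|_\Omega^2-\operatorname{tr}\Gamma\right).$$

Let $\mathcal L^*$ be the supremum of the values of all schemes. Let $n\Delta_t$ be the relative entropy of $t$ from $\mathcal N(0,(I+\Sigma)\otimes I_n)$. Expanding its definition gives

$$\frac1nI(M;t)=R_0+\frac12\left(\|x\|_\Lambda^2-\operatorname{tr}\Gamma\right)-\Delta_t . \tag{4}$$

*Lemma 4:* $\mathcal C^{\rm FD}\le\mathcal L^*$ and $\mathcal C^{\rm HD}\le\frac12(\mathcal L^*+R_0)$.

*Proof:* An FD code is a scheme whose source cost is at most $\operatorname{tr}\Gamma$. Fano's inequality gives the first claim.

In an HD code of length $2n$, the first-phase $x$ and the second-phase $(u,v)$ form a scheme. The remaining outputs are the second-phase $t$ and the first-phase $w=u+z_2$. Given $M$, these two outputs and the outputs of the scheme are independent, so mutual information is subadditive over them. Bound the two extra terms by (4) and Lemma 3(c). Since $\Omega\succeq I$ and the total source cost is at most $2n\operatorname{tr}\Gamma$, the sum is at most $n(\mathcal L+R_0)$. ■

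### B. Coupling the Noises

Fix a scheme and put $b=u+z_2=w-v$. Since $v$ is a function of $y$, the pairs $(y,w)$ and $(y,b)$ determine each other.

*Lemma 5:* There are standard Gaussian signals $\xi_0$ and $\xi$ with the following properties.

1. $\xi_0$ is a function of $(y,b)$, and $\langle\xi_0,C^{-1}y\rangle\ge k$.
2. $\xi$ is a function of $(M,z_1,z_2)$ and is independent of $(M,w)$.
3. $\|\xi-\xi_0\|^2\le\varepsilon\|Hx\|^2+\|u\|^2$.

*Proof:* Comparing $v+z_2$ with $\mathcal N(0,K\otimes I_n)$ gives

$$I(z_1;w|M)\le h(v+z_2)-h(z_2)\le\frac n2\left(\log\det K+\|v\|_{C^2}^2-\operatorname{tr}S^2\right)\le\frac n2\log\det K .$$

Hence

$$h(C^{-1}y|w)\ge h(z_1|M,w)+\frac n2\log\det K\ge h(z_1).$$

Apply Lemma 3(a) with $a=C^{-1}y$ and $\mathcal B=w$. This gives $\xi_0$, which is independent of $w$ and has property 1.

Apply Lemma 3(a) again with $a=\xi_0$ and $\mathcal B=(M,w)$ to obtain $\xi$. Here

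$$\mathcal D=I(\xi_0;M|w)\le I(M;y,b).$$

Property 3 now follows from Lemma 3(c). ■

Let $z_4$ be standard Gaussian and independent of everything else. Put $F=(I+\Sigma)C^{-1}$ and

$$t'=x+\gamma\xi+\sqrt{1-\varepsilon}\,z_4,\qquad e=\Lambda^{1/2}(t'-\gamma Fy).$$

By property 2, $(M,w,t')$ has the same law as $(M,w,t)$. The definitions also give

$$F=\Sigma H^{\mathsf T}+C,\qquad \Lambda F=C^{-1}. \tag{5}$$

Let $n\Delta$ be the relative entropy of $(y,b,e)$ from the standard Gaussian law on $\mathbb R^{3kn}$.

### C. The Upper Bound

*Theorem 6:* Every scheme with $\mathcal L\ge R_0$ satisfies

$$\Delta_t=O(\varepsilon),\qquad [x,x]=\Sigma+O(\gamma), \tag{6}$$

and

$$\mathcal L\le R_0+\frac\varepsilon2f_0-\Delta-\frac\kappa2\|u\|^2-\frac{\kappa\eta}2\|Qu\|^2+O(\varepsilon\kappa^{3/2}). \tag{7}$$

*Proof:* We have $I(M;t,w)\le I(M;t)+I(M;y,b)$. By (4) and Lemma 3(c),

$$\mathcal L\le R_0-\Delta_t-\frac\kappa2\|u\|^2+\frac\varepsilon2\|Hx\|^2 .$$

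Thus $\Delta_t=O(\varepsilon)$ and $\|u\|^2=O(\varepsilon/\kappa)=O(\kappa^3)$.

By Lemma 3(a), $\Lambda^{1/2}t$ is within $O(\gamma)$ in norm of a standard Gaussian signal. Since $[t,t]=[x,x]+I$, this proves (6). Lemma 5 gives

$$\langle\xi,C^{-1}z_1\rangle\ge k-O(\kappa^{3/2}). \tag{8}$$

Next, $I(M;t,w)=I(M;t',w)\le I(M;y,b,t')$. Given $(M,z_1,z_2)$, the only randomness in $t'$ is $\sqrt{1-\varepsilon}\,z_4$. Expanding the definition of $\Delta$, we obtain

$$\frac1nI(M;y,b,t')=R_0+\frac12\left(\|y\|^2+\|b\|^2+\|e\|^2-3k\right)-\frac k2\log(1-\varepsilon)-\Delta .$$

Here $\|y\|^2=k+\varepsilon\|Hx\|^2$ and $\|b\|^2=k+\|u\|^2$. Also,

$$t'-\gamma Fy=(I-\varepsilon FH)x+\gamma(\xi-Fz_1)+\sqrt{1-\varepsilon}\,z_4 .$$

The three summands are uncorrelated, so (5) yields

$$\|e\|^2=\|x\|_\Lambda^2+\operatorname{tr}\Lambda+\varepsilon\left(\operatorname{tr}K(I+\Sigma)-2\langle x,C^{-1}Hx\rangle-2\langle\xi,C^{-1}z_1\rangle\right)+O(\varepsilon^2).$$

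Since $\operatorname{tr}\Lambda-k=-\operatorname{tr}\Gamma$, it follows that

$$\mathcal L\le R_0-\Delta-\frac\kappa2\|u\|^2-\frac{\kappa\eta}2\|Qu\|^2+\frac\varepsilon2\,T+O(\varepsilon^2),$$

where

$$T=\|(H-C^{-1})x\|^2-\|C^{-1}x\|^2+\operatorname{tr}K(I+\Sigma)+k-2\langle\xi,C^{-1}z_1\rangle .$$

Now $H-C^{-1}=C^{-1}S^2\Sigma^{-1}$. By (6) and (8),

$$T\le\operatorname{tr}(KS^4\Sigma^{-1})+\operatorname{tr}K-k+O(\kappa^{3/2})=f_0+O(\kappa^{3/2}).$$

This proves (7). ■

*Remarks:*

- The bounds (3) and (7) agree to first order in $\varepsilon$. The matrix problem enters only at order $\kappa\eta\varepsilon$.
- The bound permits arbitrary nonlinear processing at the relay, even with knowledge of its future observations.

## IV. Structure of Near-Optimal Protocols

*Theorem 7:* Let $0\le\delta\le1$, and let $\eta$ be sufficiently small. If some scheme has

$$\mathcal L\ge R_\eta-\tfrac12\delta\kappa\eta\varepsilon,$$

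then some orthogonal matrix $G$ has $\operatorname{def}(G)\le\delta+O(\eta^{1/4})$.

*Proof:* Since $f_0>0$, we have $\mathcal L\ge R_0$ for small $\eta$. Put $\tilde u=u/\gamma$. Comparing (3) with (7) gives

$$\frac{2\Delta}{\kappa\varepsilon}+\|\tilde u\|^2+\eta\|Q\tilde u\|^2\le f_1+\eta(f_2+\delta)+O(\sqrt\kappa). \tag{9}$$

Hence $\|\tilde u\|=O(1)$ and $\Delta=O(\kappa\varepsilon)$. Lemma 5 then gives $\|\xi-\xi_0\|=O(\gamma)$. Define

$$\phi_0=Cy-\xi_0,\qquad \phi=Cz_1-\xi .$$

The signal $\phi_0$ is a function of $(y,b)$, and $\|\phi_0-\phi\|=O(\gamma)$. We will show that $\phi$ is essentially a linear function of $z_2$.

*1) Second moments:* By the chain rule for relative entropy and Lemma 3(b), $\|\mathbb E[e|y,b]\|^2\le2\Delta$. So every function $\psi$ of $(y,b)$ with $\|\psi\|=O(1)$ satisfies

$$[x,\psi]+\gamma[\xi,\psi]-\gamma F[y,\psi]=O(\gamma\sqrt\kappa). \tag{10}$$

Take $\psi=y$. We have

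$$[x,y]=\gamma\Sigma H^{\mathsf T}+O(\varepsilon),\qquad [\xi,y]=[\xi,z_1],\qquad [y,y]=I+O(\varepsilon).$$

By (5), equation (10) becomes

$$[\xi,z_1]=C+O(\sqrt\kappa). \tag{11}$$

It follows that

$$[\phi,\phi]=S^2+O(\sqrt\kappa),\qquad [\xi,\phi]=-S^2+O(\sqrt\kappa),\qquad [z_1,\phi]=O(\sqrt\kappa). \tag{12}$$

Now take $\psi=\phi_0$ in (10) and use (12). This gives

$$[x,\phi_0]=\gamma\left(S^2+O(\sqrt\kappa)\right). \tag{13}$$

*2) Replicating the noise:* Keep $M$ fixed and draw $L=\kappa^{-3}$ independent copies of $(z_1,z_2)$. Each copy determines copies of $y,b,\xi,\phi_0,\phi$. A bar denotes the sum of the copies divided by $\sqrt L$. Since $L\varepsilon=\kappa$,

$$\bar y=\sqrt\kappa\,Hx+\bar z_1,\qquad \bar b=\sqrt\kappa\,\tilde u+\bar z_2 .$$

Put $\mathcal B=(\bar y,\bar b)$, $\hat x=\mathbb E[x|\mathcal B]$ and $\Sigma_{\mathcal B}=\operatorname{Cov}(x|\mathcal B)$.

The average relative entropy of the law of $t$ given $\mathcal B$ from $\mathcal N(0,(I+\Sigma)\otimes I_n)$ is $n\Delta_t+I(t;\mathcal B)$. This is $O(\kappa n)$, by (6), the bound $I(t;\mathcal B)\le I(M;\mathcal B)$, and Lemma 3(c).

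Apply Lemma 3(b) to $\Lambda^{1/2}t$, whose conditional covariance is $\Lambda^{1/2}(I+\Sigma_{\mathcal B})\Lambda^{1/2}$. Each eigenvalue $\lambda$ obeys $|\lambda-1|\le\sqrt{2\omega}+2\omega$, where $\omega=\lambda-1-\log\lambda$. We conclude that

$$\|\hat x\|=O(\sqrt\kappa),\qquad \|\Sigma_{\mathcal B}-\Sigma\|_1=O(\sqrt\kappa). \tag{14}$$

The pair $\mathcal B$ is a sufficient statistic for $M$ from all the copies of $(y,b)$, and $\bar\phi_0$ is a function of these copies. Therefore

$$[\hat x,\bar\phi_0]=[x,\bar\phi_0]=\sqrt L\,[x,\phi_0].$$

Moreover, $\|\bar\phi_0-\bar\phi\|\le\sqrt L\,\|\phi_0-\phi\|=O(\sqrt\kappa)$. With (13) and (14), this gives

$$\langle\Sigma^{-1}\hat x,\bar\phi\rangle=\sqrt\kappa\,f_1+O(\kappa). \tag{15}$$

*3) Extracting the linear part:* Define the $kn\times kn$ matrices

$$J_1=\mathbb E[\xi z_1^{\mathsf T}|M],\qquad J=-\mathbb E[\xi z_2^{\mathsf T}|M].$$

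Given $M$, each is a cross-covariance of standard Gaussian vectors, so each has operator norm at most $1$. Write

$$\phi=(C-J_1)z_1+Jz_2+\phi' .$$

Given $M$, the remainder $\phi'$ is orthogonal to all affine functions of $(z_1,z_2)$.

The estimate $\hat x$ is a function of $(M,\bar z_1,\bar z_2)$. By Lemma 3(d) and (14), the remainder contributes $O(\sqrt{\kappa/L})$ to (15). Apply Lemma 3(c) to the two linear terms and divide by $\sqrt\kappa$:

$$\tau\!\left(\Sigma^{-1}\Sigma_{\mathcal B}H^{\mathsf T}(C-J_1)^{\mathsf T}\right)+\tau\!\left(\Sigma^{-1}\operatorname{Cov}(x,\tilde u|\mathcal B)J^{\mathsf T}\right)=f_1+O(\sqrt\kappa).$$

By (14), replacing $\Sigma_{\mathcal B}$ by $\Sigma$ changes the first term by $O(\sqrt\kappa)$. That term then becomes $\operatorname{tr}((C-[\xi,z_1])H)$, which is $O(\sqrt\kappa)$ by (11).

In the second term, $J$ may be replaced by $\hat J=\mathbb E[J|\mathcal B]$. Defining

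$$u^*=\hat J^{\mathsf T}\Sigma^{-1}(x-\hat x),$$

we obtain

$$\langle u^*,\tilde u\rangle=f_1+O(\sqrt\kappa). \tag{16}$$

*4) The source signal is linear:* Two orthogonal decompositions give

$$\|\Sigma^{-1/2}\phi\|^2=\|\Sigma^{-1/2}\hat J\|_2^2+\Theta,$$

where

$$\Theta=\|\Sigma^{-1/2}(J-\hat J)\|_2^2+\|\Sigma^{-1/2}(\phi-Jz_2)\|^2 .$$

By (12), $\|\Sigma^{-1/2}\phi\|^2=f_1+O(\sqrt\kappa)$. By (14), $\|u^*\|^2=\|\Sigma^{-1/2}\hat J\|_2^2+O(\sqrt\kappa)$. Hence $\|u^*\|^2=f_1-\Theta+O(\sqrt\kappa)$, and (16) yields

$$\|\tilde u\|^2=f_1+\|\tilde u-u^*\|^2+\Theta+O(\sqrt\kappa).$$

Substitute this into (9), and recall that $\sqrt\kappa=\eta^2$. We find

$$\|\tilde u-u^*\|^2+\Theta=O(\eta),\qquad \|Q\tilde u\|^2\le f_2+\delta+O(\eta). \tag{17}$$

*5) The matrix is nearly orthogonal:* By (17), $\|\xi-(Cz_1-Jz_2)\|=O(\sqrt\eta)$. Given $M$, the signals $\xi$ and $Cz_1-Jz_2$ have covariances $I$ and $C^2+JJ^{\mathsf T}$. For any signals $a$ and $a'$,

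$$\big\|\mathbb E[aa^{\mathsf T}-a'{a'}^{\mathsf T}|M]\big\|_1\le\|a-a'\|\,(\|a\|+\|a'\|).$$

Therefore $\|JJ^{\mathsf T}-S^2\|_1=O(\sqrt\eta)$.

Let $G^{\mathsf T}$ be the orthogonal matrix obtained from $S^{-1}J$ by replacing its singular values by $1$. It is a function of $M$. Since $(\sigma-1)^2\le|\sigma^2-1|$ for $\sigma\ge0$,

$$\|J-SG^{\mathsf T}\|_2=O(\eta^{1/4}),\qquad \|\xi-(Cz_1-SG^{\mathsf T}z_2)\|=O(\eta^{1/4}). \tag{18}$$

*6) The matrix is nearly block diagonal:* Since $\xi$ is independent of $(M,w)$, we have $\langle C^2GAC^{-1}\xi,w\rangle=0$. Substitute (18) and $w=v+u+z_2$. With $\zeta=\tau(C^2GA^2G^{\mathsf T})$, this gives

$$\zeta=\langle GAz_1,C^2v\rangle+O(\eta^{1/4})\le\frac\zeta2+\frac12\operatorname{tr}S^2+O(\eta^{1/4}).$$

The inequality uses the relay's power constraint. As $A^2=K-I$, it follows that

$$\tau(C^2GKG^{\mathsf T})-k\le O(\eta^{1/4}).$$

Every block row and every block column of $G$ has squared Frobenius norm $mn$. Consequently,

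$$\operatorname{tr}(C^2GKG^{\mathsf T})-kn=\sum_{i,i'}\left(\frac{c_i^2}{c_{i'}^2}-1-\log\frac{c_i^2}{c_{i'}^2}\right)|G_{ii'}|_F^2 .$$

The coefficients vanish for $i=i'$ and are positive constants for $i\ne i'$. Hence

$$\|G-G^{\rm bd}\|_2^2=O(\eta^{1/4}). \tag{19}$$

*7) The matrix nearly satisfies the constraint:* By (14), (17) and (18),

$$\|Q\tilde u\|^2=\tau\!\left(QGS\Sigma^{-1}SG^{\mathsf T}Q^{\mathsf T}\right)+O(\eta^{1/4})=f_2+\|QGP\|_2^2+O(\eta^{1/4}).$$

The second part of (17) now gives $\|QGP\|_2^2\le\delta+O(\eta^{1/4})$. Together with (19), this shows that $\mathbb E\operatorname{def}(G)\le\delta+O(\eta^{1/4})$. Some value of $M$ therefore gives the required matrix. ■

## V. Uncomputability of the Capacity

*Theorem 8:* Fix either mode of operation. Let $\mathcal F$ be any function of the channel (1) with $\mathcal C_{\rm NAF}\le\mathcal F\le\mathcal C$. Then $\mathcal F$ is not computable from above. In particular, neither $\mathcal C$ nor $\mathcal C_{\rm NAF}$ is computable.

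*Proof:* Given a Turing machine, form the data of Lemma 1 and the channels of Section II-B for $j=2,3,\dots$. Let $\mathcal F_j$ be the value of $\mathcal F$ on the $j$th channel. Let $r_j$ be $R_{1/j}$ under FD and $\frac12(R_{1/j}+R_0)$ under HD. The channels and the numbers $r_j$ are computable from the machine and $j$.

If the machine halts, Theorem 2 gives $\mathcal F_j\ge r_j$ for every $j$.

If it does not halt, choose $\delta\in(0,1]$ such that every orthogonal matrix has defect at least $2\delta$. For all large $j$, Theorem 7 then gives

$$\mathcal L^*\le R_\eta-\tfrac12\delta\kappa\eta\varepsilon .$$

By Lemma 4, $\mathcal F_j<r_j$ for these $j$.

Thus the machine fails to halt exactly when $\mathcal F_j<R<r_j$ for some $j$ and some rational $R$. If $\mathcal F$ were computable from above, we could search for such a pair. The non-halting machines would then be recursively enumerable, which is false. ■

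*Corollary 9:* Let $g$ be a computable function with $g(N)/N\to0$. In either mode, no algorithm returns a number within $g(N)$ of the capacity of every channel with $N$ antennas in total. This statement and Theorem 8, for the capacity, also hold for complex signals with $\mathbb{CN}(0,1)$ noise.

*Proof:* Place $\nu$ copies of a channel in parallel and multiply both power limits by $\nu$. The resulting capacity is $\nu\mathcal C$. Indeed, $\nu$ codes can be run side by side. Conversely, one use of the parallel channel can be simulated by $\nu$ uses of the original.

An algorithm with error $g$ would therefore give $\mathcal C$ to within $g(\nu N)/\nu$ for every $\nu$. This would make $\mathcal C$ computable.

A complex channel with real matrices is, after scaling, the parallel channel with $\nu=2$. ■

*Corollary 10:* Under HD, let $\mathcal C_p$ be the best rate of a linear NAF protocol with frame parameter $p$. No algorithm, given a channel and a rational $\delta>0$, returns a $p_0$ with $\max_{p\le p_0}\mathcal C_p\ge\mathcal C_{\rm NAF}-\delta$.

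*Proof:* For fixed $p$, the protocol induces a Gaussian vector channel with quadratic costs. So $e^{4p\,\mathcal C_p}$ is the maximum of a ratio of determinants over a compact semialgebraic set of relay matrices and input covariances. It is computable by Tarski's decision procedure. An algorithm for $p_0$ would then compute $\mathcal C_{\rm NAF}$. ■

*Remarks:*

- The diversity-multiplexing tradeoff is insensitive to a bounded gap in rate. Theorem 8 is therefore consistent with its exact determination in [1], [6], [7].
- In [1], short frames attain the optimal tradeoff of the amplify-and-forward protocols studied there. Corollary 10 shows that no computable bound on the frame length exists for the exact rate of multi-antenna linear NAF protocols.

## Appendix I
## Proof of Lemma 1

The notation in this appendix is local. We use MIP\*=RE [20] in the synchronous form stated in [21, Theorem 1.1].

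*An algorithm maps each Turing machine to a game. The game consists of finite sets $\mathcal X$ and $\mathcal A=\{1,\dots,r\}$, a rational probability distribution $\mu$ on $\mathcal X^2$, and a set of losing tuples $(x,a,y,b)$. A strategy is a family of orthogonal projections $E_{xa}$ on some $\mathbb C^d$, with $\sum_aE_{xa}=I$ for every $x$. Its loss is*

$$\sum_{\text{losing }(x,a,y,b)}\mu(x,y)\,\frac{\operatorname{tr}(E_{xa}E_{yb})}{d}.$$

*If the machine halts, some strategy has loss $0$. Otherwise every strategy has loss at least $1/2$.*

Call a tuple $f=(x,a,y,b)$ *forbidden* if it is losing and $\mu(x,y)>0$, or if $x=y$ and $a\ne b$.

*1) Construction:* Index the coordinates of $\mathbb R^m$ by pairs $(x,a)$ and by pairs $(f,i)$, where $f$ is forbidden and $1\le i\le3$. The coordinates with a common first index form a *group*. Consider a matrix $W$ on $\mathbb R^m\otimes\mathbb R^n$, viewed as an array of $n\times n$ entries. Write $W_x$ and $W_f$ for its diagonal groups. We impose these constraints.

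- Entries joining different groups vanish.
- $W_f(1,3)=W_f(2,2)=0$ for every forbidden $f$.
- $W_f(1,1)=W_x(a,1)$ and $W_f(2,1)=W_y(b,1)$ for every forbidden $f=(x,a,y,b)$.

Each constraint can be written as $q^{\mathsf T}Wp=0$ with nonzero integer vectors $p,q$. This is clear for the first two kinds. Given the first kind, the equation $W_f(1,1)=W_x(a,1)$ is obtained from $q=e_{f,1}-e_{x,a}$ and $p=e_{f,1}+e_{x,1}$. The other equation is similar.

List the resulting pairs as $(q_l,p_l)$, $1\le l\le\ell$. Let $P$ have blocks

$$P_0=I,\qquad P_l=I-p_lp_l^{\mathsf T}/|p_l|^2 .$$

Let row $l$ of $Q$ contain $q_l^{\mathsf T}$ in block $0$, $-q_l^{\mathsf T}$ in block $l$, and zeros elsewhere. Row $l$ of $QG^{\rm bd}P$ is then

$$q_l^{\mathsf T}G_{00}-q_l^{\mathsf T}G_{ll}P_l . \tag{20}$$

*2) The machine halts:* Take a strategy of loss $0$. Then $E_{xa}E_{yb}=0$ for every forbidden tuple. Identifying $\mathbb C^d$ with $\mathbb R^{2d}$ makes the projections real.

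Put $W_x(a,a')=E_{x,\,a-a'+1}$, with the second index taken modulo $r$. For $f=(x,a,y,b)$, write $E=E_{xa}$ and $E'=E_{yb}$, and put

$$W_f=\begin{bmatrix}E&I-E&0\\E'&0&I-E'\\I-E-E'&E&E'\end{bmatrix}.$$

In each of these arrays the entries are projections, and every row and column sums to $I$. Such arrays, familiar from [26], are orthogonal matrices. Their direct sum $W$ satisfies all the constraints. By (20), $G=\operatorname{diag}(W,\dots,W)$ has defect zero.

*3) The machine does not halt:* Let $\operatorname{def}(G)=\delta$. Write $X\approx Y$ when $|X-Y|_F=O(\sqrt{\delta n})$. This relation is preserved by multiplication by matrices of bounded operator norm.

The contraction $W=G_{00}$ satisfies $W^{\mathsf T}W\approx I$ and $WW^{\mathsf T}\approx I$. Multiplying (20) on the right by $p_l$ gives $q_l^{\mathsf T}Wp_l\approx0$. So all the constraints hold approximately.

Put $T_{xa}=W_x(a,1)$ and $N_{xa}=T_{xa}^{\mathsf T}T_{xa}$. Column $(x,1)$ of $W$ gives $\sum_aN_{xa}\approx I$. For a forbidden $f$, rows $(f,1)$ and $(f,2)$ give $T_{xa}T_{yb}^{\mathsf T}\approx0$. Hence $N_{xa}N_{yb}\approx0$.

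It remains to replace the $N_{xa}$ by projections. Let $Z_x=\sum_a aN_{xa}$. Partition $\mathbb R$ according to the nearest element of $\mathcal A$, and let $E_{xa}$ be the corresponding spectral projections of $Z_x$. These form a strategy.

The relations above give $(Z_x-aI)N_{xa}\approx0$. On the range of $I-E_{xa}$, the eigenvalues of $Z_x-aI$ have absolute value at least $1/2$. Thus $(I-E_{xa})N_{xa}\approx0$. For $b\ne a$, it follows that $E_{xa}N_{xb}=E_{xa}(I-E_{xb})N_{xb}\approx0$. Therefore

$$E_{xa}\approx\sum_bE_{xa}N_{xb}\approx E_{xa}N_{xa}\approx N_{xa}.$$

For every forbidden tuple, we now have

$$\operatorname{tr}(E_{xa}E_{yb})=|E_{xa}E_{yb}|_F^2=O(\delta n).$$

The strategy has loss $O(\delta)$. Since its loss is at least $1/2$, the defect $\delta$ is bounded below by a positive constant independent of $n$. ■

## Appendix II
## Proof of Lemma 3

(a) Define $g_i$ by applying the conditional distribution function of $a_i$ given $(\mathcal B,a_1,\dots,a_{i-1})$, followed by the standard Gaussian quantile function. The $g_i$ are independent standard Gaussian variables, jointly independent of $\mathcal B$.

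Talagrand's inequality [24] in one dimension says that this monotone coupling has mean squared error at most twice the relative entropy from $\mathcal N(0,1)$. Sum over $i$ and use the chain rule. The equivalent form follows from

$$2\mathcal D=\mathbb E|a|^2-d+2h(g)-2h(a|\mathcal B).$$

(b) Use the last identity and the bound $h(a|\mathcal B)\le\frac12\mathbb E\log\det(2\pi e\,\Xi)$.

(c) The mutual information is at most the average relative entropy of $\mathcal N(\theta,I)$ from $\mathcal N(0,I)$, which is $\frac12\mathbb E|\theta|^2$.

Differentiating Bayes' formula shows that the Jacobian of $\hat x$ with respect to the observation is $\operatorname{Cov}(x,\theta\,|\,\theta+z)$. Both $\hat x$ and its Jacobian are bounded, since $M$ is finite-valued. Gaussian integration by parts in $z$, with $M$ fixed, gives the identity.

(d) By symmetry, $\mathbb E[\bar\psi|\bar z]=\sqrt L\,\mathbb E[\psi(z^{(1)})|\bar z]$. The vectors $z^{(1)}$ and $\bar z$ are standard Gaussian with correlation $L^{-1/2}$. The conditional expectation therefore multiplies the Hermite component of degree $i$ by $L^{-i/2}$. The components of degrees $0$ and $1$ vanish by hypothesis. So the squared norm is at most $L\cdot L^{-2}\,\mathbb E|\psi(z)|^2$. ■
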